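\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bd}{\mathbf d}
\newcommand{\bs}{\mathbf s}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Mon}{Mon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}{Example}[section]

\title{Calogero--Moser determinants and finiteness of $G$-operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
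We study the arithmetic of linear differential equations with prescribed singular points by means of polynomial functions on the space of Fuchsian systems. After determining the structure of a filtered space of determinants, we prove that a fixed curve over $\Qb$ carries only finitely many irreducible connections of given rank and bounded global inverse radius. No bound on the height or on the field of definition is assumed. As applications, we obtain finiteness theorems for Dwork's accessory parameter problem and for the differential equations of power series with integer coefficients.
\end{abstract}

\maketitle

\section{Introduction}

A linear differential system $y'=Gy$ over $\Qb(x)$ is called a \emph{$G$-operator} if its global inverse radius $\rho(G)$ is finite (see Definition \ref{def:rho}). This number, introduced by Bombieri \cite{Bom}, adds up over all primes $p$ the failure of the solutions to converge on the $p$-adic generic unit disc. The minimal equation of a $G$-function is a $G$-operator, and so is every factor of a Picard--Fuchs equation (cf.\ \cite{An1}, \cite{DGS}). The Bombieri--Dwork conjecture asserts that every irreducible $G$-operator is such a factor.

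Equations of geometric origin are scarce. By Deligne \cite{De}, only finitely many $\Q$-local systems of given rank on a fixed curve are direct factors of polarizable integral variations of Hodge structure. The Bombieri--Dwork conjecture therefore leads one to expect finiteness theorems for $G$-operators with prescribed singular points (cf.\ \cite[\S4]{Li}). A concrete form of the question is Dwork's \emph{accessory parameter problem} \cite{Dw1}. Once the singular points and exponents of a Fuchsian equation are fixed, which values of the remaining parameters give a $G$-operator, or a solution with integer coefficients?

The answer is known in rank one (\cite{CC}, \cite{An2}, \cite{Bo}), and for rigid systems, which have no accessory parameters \cite{Ka2}. For non-rigid equations there are results modulo $p$ \cite{Dw2}, results at a fixed prime \cite{Beu}, and numerical searches \cite{Za}. The holonomy bounds of Calegari--Dimitrov--Tang \cite{CDT} and Bost--Charles \cite{BC} give finiteness for series with integer coefficients, but they require a lower bound on a conformal radius, which restricts the position of the singular points.

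The purpose of this paper is to prove finiteness unconditionally, in every rank and for every position of the singular points.

\begin{Theorem}\label{thm:main}
Let $S\subset\Qb$ be a finite set and let $r\ge1$. There are constants $C=C(S,r)$ and $c=c(\#S,r)$ with the following property. For every $T\ge0$, the irreducible systems of rank $r$ over $\Qb(x)$ which are nonsingular outside $S\cup\{\infty\}$ and satisfy $\rho\le T$ fall into at most $C\exp(cT)$ equivalence classes.
\end{Theorem}

Apparent singularities are allowed anywhere, and nothing is assumed about the exponents, the height or the field of definition. The same statement holds on any curve (Corollary \ref{cor:curve}). The bound on $\rho$ cannot be dropped, and exponential growth in $T$ does occur (Example \ref{ex:sharp}). For series with integer coefficients the bound on $\rho$ is automatic, and we obtain the following.

\begin{Corollary}\label{cor:integer}
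Fix $S$ and $r$. Consider the $G$-functions whose Taylor coefficients are algebraic integers and whose minimal differential equation has order at most $r$ and is nonsingular outside $S\cup\{\infty\}$. The irreducible factors of all these equations fall into finitely many equivalence classes.
\end{Corollary}

Our proof bounds the number of equations. It gives no bound for their heights, and it does not show that they are of geometric origin.

The paper is organized as follows.

In \S\ref{sec:G}, we recall the facts on $G$-operators that we need, and reduce Theorem \ref{thm:main} to a statement on Fuchsian systems with fixed exponents.

In \S\ref{sec:det}, we construct a filtered space $\Lambda=\bigcup\Lambda_k$ of polynomials on the space of Fuchsian systems. It has two sets of generators. The first consists of determinants of Calogero--Moser type, whose archimedean size is controlled by Hadamard's inequality. The second consists of determinants of Taylor coefficients of solutions, whose denominators are controlled by $\rho$. Determinants of both kinds are familiar as tau functions (\cite{SW}, \cite{Wi}, \cite{GM}).

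In \S\ref{sec:jets}, we estimate the rank of $\Lambda_k$ on the jets at finitely many systems. The lower bound comes from approximating traces of monodromy by elements of $\Lambda$.

In \S\ref{sec:proof}, we apply the product formula to an interpolation determinant, in the manner of Laurent \cite{La} and Bost \cite{Bo}. For polynomials of degree $k$ and jets of order $j$, the archimedean places contribute $-\frac k2\log k$ and the finite places contribute $k\log j+O(k(T+1))$. Hence $k/j^2$ is bounded, whereas a large number of systems forces it to be large. The model for this argument is the Chudnovskys' proof in rank one \cite{CC}, with $\Lambda$ in the role of the theta functions.

In \S\ref{sec:appl}, we give the applications and some examples.

\section{$G$-operators and Fuchsian systems}\label{sec:G}

\subsection{The global inverse radius}

We fix an embedding $\Qb\subset\C$. Two systems of rank $r$ are \emph{equivalent} if they are related by $y\mapsto Wy$ with $W\in GL_r(\Qb(x))$. A system is \emph{irreducible} if it is not equivalent to a block triangular one. By specialization, both notions are unchanged when $\Qb$ is replaced by $\C$. We call a system \emph{nonsingular} at $a\in\Qb$ if it has a fundamental matrix in $GL_r(\Qb((x-a)))$.

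For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual absolute value of $\Q_v$, and set $d_v=[K_v:\Q_v]/[K:\Q]$. For finite $v$, let $\|\cdot\|_v$ be the Gauss norm on $K(x)$. The norm of a matrix is the maximum of the norms of its entries.

\begin{Definition}\label{def:rho}
For $G\in M_r(K(x))$, define matrices $G_{[s]}$ by requiring $y^{(s)}/s!=G_{[s]}y$ for all solutions of $y'=Gy$. Set
\[
R_v(G)=\min\Bigl(1,\ \liminf_{s\to\infty}\|G_{[s]}\|_v^{-1/s}\Bigr),\qquad
\rho(G)=\sum_{v\nmid\infty}d_v\log\frac1{R_v(G)}.
\]
\end{Definition}

We quote the following results.

\begin{Theorem}[cf.\ {\cite[Ch.\ IV]{An1}}, {\cite[Ch.\ III, IV, VII]{DGS}}]\label{thm:known}\
\begin{enumerate}
\item $R_v$ and $\rho$ are invariant under equivalence and under extension of $K$. For a block triangular system, $R_v$ is the minimum of its values on the diagonal blocks.
\item {\rm(Katz \cite{Ka1}, Bombieri \cite{Bom})} A $G$-operator has regular singularities and rational exponents.
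\item {\rm(Dwork--Robba \cite{DR})} If $G$ has rank $\mu$, then for all $s\ge1$,
\[
\|G_{[s]}\|_v\le\bigl(s\max(1,\|G\|_v)\bigr)^{\mu-1}R_v(G)^{-s}.
\]
\end{enumerate}
\end{Theorem}

\subsection{Reduction to Fuchsian systems}

Enlarging $S$ if necessary, we write $S=\{a_1,\dots,a_{m-1}\}$ with $m\ge3$, and we choose an integer $a_m\notin S$. Put $q(x)=\prod_{i=1}^m(x-a_i)$. We identify a point $A=(A_1,\dots,A_m)$ of the affine space $\cA=M_r^m$ with the Fuchsian system
\[
y'=A(x)y,\qquad A(x)=\sum_{i=1}^m\frac{A_i}{x-a_i}.
\]
We also put $A_0=A_1+\dots+A_m$.

\begin{Lemma}\label{lem:fuchs}
A $G$-operator of rank $r$ which is nonsingular outside $S\cup\{\infty\}$ is equivalent to some $A\in\cA(\Qb)$ such that $A_0,\dots,A_m$ have rational eigenvalues. If it is irreducible, these eigenvalues can be taken of absolute value at most a constant $B_0=B_0(m,r)$.
\end{Lemma}

\begin{proof}
The argument goes back to Plemelj and Bolibruch (cf.\ \cite{AB}). Let $\cV$ be the extension of the system to a logarithmic connection on $\mathbf P^1$ with poles in $S\cup\{\infty\}$ and exponents in $[0,1)$. Then $|\deg\cV|\le rm$. Write $\cV=\bigoplus\cO(n_i)$ with $n_1\ge\dots\ge n_r$. In the irreducible case the sum of the first $i$ summands is not preserved by the connection, so $n_i-n_{i+1}\le m-2$. Hence $|n_i|\le2rm$ in that case.

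Let $f_1,\dots,f_r$ be a basis of formal horizontal sections at $a_m$. For $\mu\in\Z^r$, let $\cV_\mu$ be the bundle which agrees with $\cV$ away from $a_m$ and whose completed stalk at $a_m$ has the basis $(x-a_m)^{-\mu_i}f_i$. The connection is logarithmic on $\cV_\mu$, with exponents $-\mu_i$ at $a_m$.

Start with all $\mu_i=-n_1-1$, so that $H^0(\cV_\mu)=0$. Increase the $\mu_i$ one unit at a time for as long as this vanishing can be kept. The vanishing implies $\deg\cV_\mu\le-r$, so the process stops, and in the irreducible case the number of steps is bounded in terms of $m$ and $r$. At the end, increasing any one $\mu_i$ produces a section. These $r$ sections of $\cV_\mu(a_m)$ are linearly independent at $a_m$. Since $H^0(\cV_\mu)=0$, all summands of $\cV_\mu(a_m)$ have degree $\le0$. Therefore $\cV_\mu(a_m)$ is trivial, and a trivialization gives $A$.
\end{proof}

\begin{Lemma}\label{lem:den}
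Let $A\in\cA(\Qb)$. A rational eigenvalue $\theta$ of one of $A_0,\dots,A_m$ has denominator at most $C\exp\rho(A)$, where $C$ depends only on the $a_i$.
\end{Lemma}

\begin{proof}
The matrix $q^sA_{[s]}$ is a polynomial in $x$ of degree at most $s(m-1)$. Its value at $a_i$ is $q'(a_i)^s\binom{A_i}{s}$, and its coefficient of $x^{s(m-1)}$ is $\binom{A_0}{s}$. Hence $|\binom\theta s|_v\le b_v^s\|A_{[s]}\|_v$, where $b_v\ge1$ depends only on the $a_i$ and equals $1$ for almost all $v$. If $|\theta|_v>1$, then $|\binom\theta s|_v\ge|\theta|_v^s$, so $|\theta|_v\le b_v/R_v(A)$. Now take logarithms and sum over $v$.
\end{proof}

\subsection{Notations and the result}

For $r\ge2$ we set
\begin{equation}\label{eq:dims}
w=(m-1)r^2+1,\qquad g=r(m+1)-1,\qquad D=\tfrac12(w-g)\ge1.
\end{equation}
Thus $w$ is the number of moduli of Fuchsian systems, $g$ is the number of independent exponents, and $2D$ is the number of accessory parameters for generic exponents. We also set $M=r(m-1)+1$, and we fix distinct integers $x_1,\dots,x_M$ different from the $a_i$.

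From now on, $C$ denotes a positive constant which depends only on $r$, the $a_i$ and the $x_\nu$. Its value may change from line to line.

\begin{Theorem}\label{thm:fixed}
Let $r\ge2$, and let $A^1,\dots,A^n\in\cA(\Qb)$ be irreducible, pairwise inequivalent systems with $\rho\le T$. Assume that for each $i=0,\dots,m$ the matrices $A_i^1,\dots,A_i^n$ have the same characteristic polynomial, with roots of absolute value at most $B_0$. Then
\[
n\le C\exp(256\,DT).
\]
\end{Theorem}

This implies Theorem \ref{thm:main}. Indeed, by Lemmas \ref{lem:fuchs} and \ref{lem:den}, there are at most $C\exp(2r(m+1)T)$ possibilities for the characteristic polynomials. For $r=1$ they determine the system, and for $r\ge2$ we apply Theorem \ref{thm:fixed} to each possibility.

\section{A filtered space of determinants}\label{sec:det}

In this section and the next we work over $\C$, with $r\ge2$. Put $U=\C-\{a_1,\dots,a_m\}$. For a polynomial $F$ on $\cA$ of degree at most $k$, we write $[F]_k$ for its homogeneous part of degree $k$.

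\subsection{The spectral invariants}

Write
\[
\det(\lambda+A(x))=\sum_{d=0}^rc_d(x)\lambda^{r-d}.
\]
Then $c_d(x)$ is homogeneous of degree $d$ in $A$. As a function of $x$ it lies in
\[
V_d=\{\,f/q^d\ :\ f\in\C[x],\ \deg f\le d(m-1)\,\}.
\]
The map $(c_1,\dots,c_r):\cA\to V_1\oplus\dots\oplus V_r$ is dominant, because every smooth spectral curve arises from a matrix polynomial \cite[\S1]{Be}. Hence the graded subring $\cH=\bigoplus\cH_k$ of $\C[\cA]$ generated by the $c_d(y)$, $y\in U$, is a polynomial ring:
\begin{equation}\label{eq:H}
\cH=\operatorname{Sym}(V_1^*)\otimes\dots\otimes\operatorname{Sym}(V_r^*).
\end{equation}
Here $c_d(y)\in V_d^*$ is evaluation at $y$. By interpolation, the $c_d(x_\nu)$ already generate $\cH$.

Let $z_1,\dots,z_g$ be the nonconstant coefficients of the characteristic polynomials of $A_0,\dots,A_m$, with $\tr A_0$ omitted. Up to nonzero constants, they are the values of $q^dc_d$ at the $a_i$ and, for $d\ge2$, its coefficient of $x^{d(m-1)}$. So they are linearly independent elements of $\bigoplus V_d^*$. Since $\sum_d\dim V_d=g+D$, we can write
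\begin{equation}\label{eq:gens}
\cH=\C[z_1,\dots,z_g,H_1,\dots,H_D]
\end{equation}
with homogeneous $H_1,\dots,H_D$.

\subsection{The space $\Lambda$}

For distinct points $y_1,\dots,y_N\in U$, consider the $N\times N$ block matrix with $r\times r$ blocks
\begin{equation}\label{eq:CM}
B_{ll}=\lambda_l+A(y_l),\qquad B_{il}=\frac{I}{y_l-y_i}\quad(i\ne l).
\end{equation}
Expand its determinant as
\[
\Theta(y,\lambda)=\sum_{\bd\in\{0,\dots,r\}^N}E_\bd(y)\prod_l\lambda_l^{r-d_l}.
\]
The coefficient $E_\bd(y)\in\C[\cA]$ is the sum of those principal minors of (\ref{eq:CM}) at $\lambda=0$ which use $d_l$ indices from the $l$-th block. It does not change when the points with $d_l=0$ are deleted. It has degree at most $|\bd|=\sum d_l$, and
\begin{equation}\label{eq:top}
[E_\bd(y)]_{|\bd|}=\prod_lc_{d_l}(y_l).
\end{equation}

\begin{Definition}
Let $\Lambda_k\subset\C[\cA]$ be the span of the $E_\bd(y)$ with $|\bd|\le k$, for all $N$ and all $y$. Put $\Lambda_{-1}=0$ and $\Lambda=\bigcup_k\Lambda_k$.
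\end{Definition}

\begin{Proposition}\label{prop:gr}
The map $F\mapsto[F]_k$ induces an isomorphism $\Lambda_k/\Lambda_{k-1}\simeq\cH_k$. Consequently $\Lambda_k=\{F\in\Lambda:\deg F\le k\}$.
\end{Proposition}

\begin{proof}
The map is well defined and surjective by (\ref{eq:top}). Let $\phi$ be a linear form on $\C[\cA]$ which vanishes on $\Lambda_{k-1}$. For injectivity it suffices to show that $\phi|_{\Lambda_k}$ factors through $[\,\cdot\,]_k$. Put $f_\bd(y)=\phi(E_\bd(y))$, a rational function of $y$.

\medskip
\noindent{\bf Claim.} \emph{If $|\bd|=k$, then $f_\bd$ has no pole along the diagonals $y_i=y_l$.}
\medskip

This reflects the fact that the Calogero--Moser space degenerates to a symmetric power of the plane (cf.\ \cite{EG}). We give a direct proof. By symmetry we treat $y_1=y_2$. Fix distinct points $y_0,y_3,\dots,y_N\in U$ and put
\[
y_1=y_0-\e/2,\quad y_2=y_0+\e/2,\quad\lambda_1=\kappa+\mu,\quad\lambda_2=\kappa-\mu.
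\]
Write (\ref{eq:CM}) in the basis in which the first two basis vectors $e_1,e_2$ of $\C^N$ are replaced by $e_\pm=(e_1\pm e_2)/\sqrt2$. Then
\[
B_{+-}=\mu-\e^{-1}+O(\e),\qquad B_{-+}=\mu+\e^{-1}+O(\e).
\]
The blocks $B_{-l}$ and $B_{l-}$ are $O(\e)$ for $l\ge3$. All blocks other than $B_{+-}$ and $B_{-+}$ are regular at $\e=0$ and do not involve $\mu$.

Substitute $\mu=\pm\e^{-1}+\e\eta$. Multiply the block row of $e_-$ by $\e^{\pm1}$ and its block column by $\e^{\mp1}$. All entries become regular at $\e=0$. Hence $\Theta$, and with it $\phi(\Theta)$, is regular at $\e=0$ after either substitution.

By the assumption on $\phi$, the polynomial $\phi(\Theta)$ has degree at most $rN-k$ in $\lambda$. Its part of degree $rN-k$ has the coefficients $f_\bd$ with $|\bd|=k$. Fix a monomial in $\kappa,\lambda_3,\dots,\lambda_N$ of degree $rN-k-h$, where $h\ge0$. Its coefficient $F(\e,\mu)$ in $\phi(\Theta)$ has degree at most $h$ in $\mu$. We must show that the coefficient of $\mu^h$ in $F$ is regular at $\e=0$.

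Take the Laurent expansion
\[
F(\e,u/\e)=\sum_i\e^{-i}F_i(u),\qquad\deg F_i\le h.
\]
Put $u=\pm1+\e^2\eta$. The regularity of the coefficient of $\eta^b$ gives $F_i^{(b)}(\pm1)=0$ whenever $2b<i$. So $F_i$ has at least $i$ zeros, counted with multiplicity, and $F_i=0$ for $i>h$. The coefficient of $\mu^h$ in $F$ is the coefficient of $u^h$ in $\sum_i\e^{h-i}F_i(u)$, which is therefore regular. This proves the claim.

Now let $|\bd|=k$. As a function of $y_l$, the function $f_\bd$ has poles of order at most $d_l$ at the $a_i$. It is $O(y_l^{-d_l})$ at infinity, since the rows of the $l$-th block are $O(y_l^{-1})$ at $\lambda=0$. Together with the claim, this gives
\[
f_\bd\in V_{d_1}\otimes\dots\otimes V_{d_N}.
\]
The family $(f_\bd)$ is invariant under permutations of the pairs $(y_l,d_l)$. By (\ref{eq:H}), it defines a linear form $\psi$ on $\cH_k$ with $\psi(\prod c_{d_l}(y_l))=f_\bd(y)$. Then $\phi(F)=\psi([F]_k)$ for all $F\in\Lambda_k$.
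\end{proof}

Each $\Lambda_k$ is finite dimensional. Hence a pointwise limit of elements of $\Lambda$ of bounded degree lies in $\Lambda$.

\begin{Lemma}\label{lem:cas}
We have $z_i\Lambda\subset\Lambda$ for $1\le i\le g$.
\end{Lemma}

\begin{proof}
Add a point $y_0$ to $y$. Multiply its block row by $y_0-a_i$ and let $y_0\to a_i$, or multiply it by $y_0$ and let $y_0\to\infty$. At $\lambda=0$ the matrix tends to a block triangular one in both cases. Thus
\[
(y_0-a_i)^dE_{(d,\bd)}(y_0,y)\to\tr(\wedge^dA_i)E_\bd(y),\qquad
y_0^dE_{(d,\bd)}(y_0,y)\to\tr(\wedge^dA_0)E_\bd(y).\qedhere
\]
\end{proof}

\subsection{Determinants of solutions}

Write $\partial_sf=f^{(s)}/s!$. A \emph{functional of order $\le h$ at $y$} is a map $f\mapsto\sum_{s\le h}t_s\,\partial_sf(y)$. Let $\ell_1,\dots,\ell_N$ be functionals at distinct points $y_1,\dots,y_N\in U$. Let $Y_l$ be the fundamental matrix of $A$ with $Y_l(y_l)=I$. We define a polynomial on $\cA$ by the block determinant
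\[
\tau(\ell_1,\dots,\ell_N)=\det\bigl(\ell_l(x^{i-1}Y_l)\bigr)_{1\le i,l\le N},
\]
where $i$ indexes the block rows and $l$ the block columns.

\begin{Proposition}\label{prop:tau}
We have $\tau(\ell_1,\dots,\ell_N)\in\Lambda$.
\end{Proposition}

\begin{proof}
First suppose that all orders are at most $1$. By scaling and passing to a limit, we may assume $\ell_l=\partial_1+t_l\partial_0$. Replace the basis $x^{i-1}$ by $p_i=\prod_{i'\ne i}(x-y_{i'})$, and divide the $l$-th block column by $p_l(y_l)$. We obtain the matrix (\ref{eq:CM}) with $\lambda_l=t_l+p_l'(y_l)/p_l(y_l)$. So $\tau\in\Lambda$.

Higher orders are produced by collisions of points, as in \cite{Wi}. We use induction on the largest order $h\ge2$ and on the number of functionals of that order. After scaling, let $\ell_1=\sum_{s\le h}t_s\partial_s$ with $t_h=1/h$. Put $\tilde\ell_1=\sum t_s\partial_{s+1}$ at $y_1$, and $\tilde\ell_l(f)=\ell_l(f/(x-y_1))$ for $l\ge2$. Then
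\begin{equation}\label{eq:shift}
\tilde\ell_l((x-y_1)f)=\ell_l(f)\qquad(1\le l\le N).
\end{equation}
Put $b_s=1-s(1+t_{h-1}\e)/h$, and define
\begin{align*}
\ell'(f)&=\sum_{s<h}b_s\e^s\,\partial_sf(y_1)+\e^{h+1}\sum_{s\le h-2}t_s\,\partial_{s+1}f(y_1),\\
\ell''(f)&=f(y_1+\e)-\frac{\e(1+t_{h-1}\e)}{h}f'(y_1+\e)=\sum_{s\ge0}b_s\e^s\,\partial_sf(y_1).
\end{align*}
These are functionals of order less than $h$, at $y_1$ and $y_1+\e$ respectively. Since $b_h=-t_{h-1}\e$ and $b_{h+1}=-1/h+O(\e)$, we have
\[
\ell'(f)\to f(y_1),\qquad\e^{-h-1}(\ell'-\ell'')(f)\to\tilde\ell_1(f)\qquad(\e\to0).
\]

By induction, $F_\e=\e^{-r(h+1)}\tau(\ell',\ell'',\tilde\ell_2,\dots,\tilde\ell_N)$ lies in $\Lambda$, and its degree is bounded independently of $\e$. Up to the factor $\det Y_1(y_1+\e)$, which tends to $1$, we may use $Y_1$ in both of the first two block columns. Subtract one of them from the other. We see that $\pm F_\e$ tends to the determinant whose block columns are given by evaluation at $y_1$ and by $\tilde\ell_1,\dots,\tilde\ell_N$.

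Write the block rows of this determinant in the basis $1$, $(x-y_1)x^{i-1}$ $(1\le i\le N)$. The first block column becomes $(I,0,\dots,0)^t$. By (\ref{eq:shift}), the determinant equals $\tau(\ell_1,\dots,\ell_N)$.
\end{proof}

Now take $N=M$ and $\ell_\nu=\sum_st_{\nu s}\partial_s$ at the integer $x_\nu$. Then $\tau$ is homogeneous of degree $r$ in each group of variables $(t_{\nu s})_s$.

\begin{Definition}
Let $\bs=(\bs_1,\dots,\bs_M)$, where each $\bs_\nu$ is a multiset of $r$ nonnegative integers. Let $|\bs|$ be the sum of all these $Mr$ integers. We denote by $P_\bs$ the coefficient of $\prod_\nu\prod_{s\in\bs_\nu}t_{\nu s}$ in $\tau(\ell_1,\dots,\ell_M)$.
\end{Definition}

\begin{Lemma}\label{lem:P}\
\begin{enumerate}
\item $P_\bs$ is a $\Z$-linear combination of products of $Mr$ entries of matrices $A_{[s]}(x_\nu)$. In each product the indices $s$ have sum at most $|\bs|$.
\item The $P_\bs$ with $|\bs|\le k$ span $\Lambda_k$.
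\end{enumerate}
\end{Lemma}

\begin{proof}
Assertion (1) follows from the Leibniz rule and $\partial_sY_\nu(x_\nu)=A_{[s]}(x_\nu)$.

The matrix $A_{[s]}(x)$ has degree at most $s$ in $A$, with part of degree $s$ equal to $A(x)^s/s!$. So $P_\bs\in\Lambda_{|\bs|}$ by Propositions \ref{prop:gr} and \ref{prop:tau}. Moreover $[P_\bs]_{|\bs|}$ is the corresponding coefficient of
\[
\Delta_0^r\prod_\nu\det\Bigl(\sum_st_{\nu s}\frac{A(x_\nu)^s}{s!}\Bigr),
\]
where $\Delta_0$ is the Vandermonde determinant of the $x_\nu$. That is,
\begin{equation}\label{eq:topP}
[P_\bs]_{|\bs|}=\Delta_0^r\prod_\nu\frac{\mathsf m_{\bs_\nu}(A(x_\nu))}{\prod_{s\in\bs_\nu}s!},
\end{equation}
where $\mathsf m_{\bs_\nu}$ is the monomial symmetric function of the eigenvalues. Since the $c_d(x_\nu)$ generate $\cH$, the polynomials (\ref{eq:topP}) with $|\bs|=k$ span $\cH_k$. Now (2) follows from Proposition \ref{prop:gr}.
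\end{proof}

\subsection{The archimedean estimate}

In the next statement it is essential that $C$ does not depend on $A$.

\begin{Proposition}\label{prop:arch}
Let $|\bs|=k\ge1$. There exists $Q_\bs\in P_\bs+\Lambda_{k-1}$ such that
\[
|Q_\bs(A)|\le C^kk^{-k}\max(\|A\|,\sqrt k)^k\qquad\text{for all }A\in\cA.
\]
\end{Proposition}

\begin{proof}
Express $\prod_\nu\mathsf m_{\bs_\nu}$ as a polynomial in the $Mr$ elementary symmetric functions $c_d(x_\nu)$. If these have absolute value at most $1$, the roots have absolute value at most $2$. By Cauchy's inequality, the absolute values of the coefficients therefore have sum at most $C^k$. The product of the factorials in (\ref{eq:topP}) is at least $k!/(Mr)^k$.

By Proposition \ref{prop:gr}, it now suffices to prove the following. For every product $\Pi=\prod_lc_{d_l}(x_{\nu_l})$ of degree $k$ with all $d_l\ge1$, there is $Q\in\Lambda_k$ with
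\begin{equation}\label{eq:goal}
[Q]_k=\Pi,\qquad|Q(A)|\le C^k\omega^k,\quad\text{where }\omega=\max(\|A\|,\sqrt k).
\end{equation}

Fix $0<\eta<1/2$ such that the squares $x_\nu+[0,\eta]+\sqrt{-1}\,[0,\eta]$ lie in $U$. Let $h=\lceil\sqrt k\rceil$. In each square take a square grid of $h^2$ points with mesh $\eta/h$. Number its points $y_{\nu,1},\dots,y_{\nu,h^2}$ so that consecutive points are neighbours in the grid. Let $y$ be the collection of all these $N=Mh^2\le4Mk$ points.

Apply Lagrange interpolation to $q^{d_l}c_{d_l}$ with the nodes $y_{1,l},\dots,y_{M,l}$. This writes the $l$-th factor of $\Pi$ as a combination of $c_{d_l}(y_{1,l}),\dots,c_{d_l}(y_{M,l})$. The coefficients are bounded by $C$, because the nodes lie in disjoint compact subsets of $U$. Different factors use different nodes. Hence by (\ref{eq:top}), $\Pi=[Q]_k$ for some
\[
Q=\sum_{|\bd|=k}b_\bd E_\bd(y),\qquad\sum|b_\bd|\le C^k.
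\]

It remains to bound $E_\bd(y)$. Let $|\lambda_l|=\omega$ for all $l$. In (\ref{eq:CM}), replace the block row of each point $u=y_{\nu,l}$ with $l\ge2$ by its difference with the original block row of $u'=y_{\nu,l-1}$. This does not change $\Theta$. The new entries in the block columns of $u$ and $u'$ are bounded by $C\omega$. In the block column of any other point $u''$, the new block is a scalar of absolute value
\[
\frac{|u-u'|}{|u''-u|\,|u''-u'|}\le\frac{2\eta}{h\,|u''-u|^2}.
\]
The sum of $|\xi|^{-4}$ over the nonzero Gaussian integers $\xi$ converges, so the squares of these numbers have sum at most $Ch^2$. Thus each new row has Euclidean norm at most $C\omega$. Each of the $Mr$ unchanged rows has norm at most $C\omega h$.

Hadamard's inequality gives $|\Theta|\le(C\omega)^{rN}h^{Mr}$. Cauchy's inequality in $\lambda$ then gives
\[
|E_\bd(y)|\le C^{rN}h^{Mr}\omega^k.
\]
Since $N\le4Mk$, this proves (\ref{eq:goal}).
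\end{proof}

\section{Jets and monodromy}\label{sec:jets}

\subsection{Notations and the result}

Let $A^1,\dots,A^n$ be as in Theorem \ref{thm:fixed}. For $j\ge1$, let $J_j$ be the map which sends a holomorphic function on $\cA$ to its Taylor coefficients of order $<j$ at these $n$ points. Put
\[
\chi_j(k)=\dim J_j(\Lambda_k).
\]
Constants implied by $O(\cdot)$, and the meaning of ``$j$ large'', may depend on the points $A^\iota$. The constants $C$ do not.

\begin{Proposition}\label{prop:rank}\
\begin{enumerate}
\item For all $j$ and $k$, we have $\chi_j(k)\le j^g(k+1)^D$.
\item There is a positive integer $C_1$, depending only on $r$, the $a_i$ and the $x_\nu$, such that
\[
\chi_j(C_1n^2j^2)\ge nj^w/C_1\qquad\text{for all large }j.
\]
\end{enumerate}
\end{Proposition}

\subsection{The monodromy map}

Let $\pi:\mathbf D\to U$ be the universal covering by the unit disc, with $\pi(0)=x_1$. Let the covering group $\Gamma$, which is free of rank $m$, act on the right. Let $Y$ be the fundamental matrix of $A$ on $\mathbf D$ with $Y(0)=I$, and write $Y(\zeta\gamma)=Y(\zeta)\mathsf M_\gamma$. This defines a holomorphic map
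\[
\Mon:\cA\longrightarrow\operatorname{Hom}(\Gamma,GL_r)\simeq GL_r^m
\]
between manifolds of the same dimension. Let $\cJ$ be its Jacobian determinant.

\begin{Lemma}\label{lem:jac}
There is an integer $b$, depending only on $r$, the $a_i$ and $x_1$, such that $\cJ$ vanishes to order less than $b$ at every $A$ for which the eigenvalues of $A_0,\dots,A_m$ have absolute value at most $B_0$.
\end{Lemma}

\begin{proof}
For $s\ge1$, let $W_s\subset\cA$ be the hypersurface $\prod_{i=0}^m\det(s-\operatorname{ad}A_i)=0$. These hypersurfaces form a locally finite family.

Suppose that $A$ lies on no $W_s$, and let $\dot A$ be a tangent vector killed by $d\Mon$. Then $Z=\dot YY^{-1}$ is single valued and of moderate growth, hence rational. It satisfies
\[
Z'=[A(x),Z]+\dot A(x),\qquad Z(x_1)=0.
\]
A pole of $Z$ of order $s\ge1$ at $a_i$ or at $\infty$ would make $\pm s$ an eigenvalue of $\operatorname{ad}A_i$ or of $\operatorname{ad}A_0$. So $Z=0$ and $\dot A=0$.

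Hence the divisor of $\cJ$ has the form $\sum m_WW$, where $W$ runs over the irreducible components of the $W_s$. Only the $W_s$ with $s\le2B_0$ can contain a point as in the statement. The multiplicity of $W$ at any point is at most $\deg W$. So we may take $b=1+\sum m_W\deg W$, summed over the components of these finitely many $W_s$.
\end{proof}

We use two facts of invariant theory (cf.\ \cite{Pr}, \cite{LM}). First, there is a finite set $\Gamma_0\subset\Gamma$ such that the traces $t_\gamma=\tr\mathsf M_\gamma$, $\gamma\in\Gamma_0$, generate the ring of conjugation invariants of $GL_r^m$. Second, these traces separate non-isomorphic irreducible representations, and their differentials span a space of dimension $w$ at each irreducible representation. We fix $\Gamma_0$, and we also regard the $t_\gamma$ as functions on $\cA$.

\begin{Lemma}\label{lem:approx}
There is a positive integer $C_2$, depending only on $r$, the $a_i$ and $x_1$, with the following property. Let $B>0$, and let $N$ be large in terms of $B$. For every product $F$ of at most $N$ of the functions $t_\gamma$, $\gamma\in\Gamma_0$, there exists $F'\in\Lambda_{C_2N^2}$ such that
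\[
\sup_{\|A\|\le B}|F(A)-F'(A)|\le\exp(-N^2).
\]
\end{Lemma}

\begin{proof}
Write $F=t_{\gamma_1}\cdots t_{\gamma_{N'}}$, and choose $\gamma_l\in\Gamma_0$ arbitrarily for $N'<l\le N$. Fix a closed disc $|x-x_1|\le\eta<1$ in $U$, and lift it to a neighbourhood of $0$ in $\mathbf D$. Let $y_1,\dots,y_N$ be equally spaced points on its boundary, with lifts $\zeta_l$. Their Vandermonde determinant $\Delta_y$ satisfies $|\Delta_y|\ge\eta^{N^2}$.

Let $\mu_l$ be an automorphism of $\mathbf D$ with $\mu_l(0)=\zeta_l$, and put $u_l=\mu_l^{-1}(\zeta_l\gamma_l)$. By compactness there is $0<t_0<1$, independent of $N$, $l$ and $F$, with $|u_l|\le t_0^2$. For $|t|\le1$ put $\varphi_l(t)=\mu_l(tu_l/t_0)$. These points stay in a fixed compact subset of $\mathbf D$, and
\[
\varphi_l(0)=\zeta_l,\qquad\varphi_l(t_0)=\zeta_l\gamma_l.
\]
Let $\Phi(t,A)$ be the coefficient of $\lambda_1\cdots\lambda_{N'}$ in
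\begin{equation}\label{eq:loop}
\Delta_y^{-r}\det\Bigl(y_l^{i-1}I+\lambda_l\,\pi(\varphi_l(t))^{i-1}\,Y(\varphi_l(t))Y(\zeta_l)^{-1}\Bigr)_{1\le i,l\le N}.
\end{equation}
At $t=t_0$ the expression (\ref{eq:loop}) equals $\prod_l\det(I+\lambda_l\mathsf M_{\gamma_l})$. So $\Phi(t_0,A)=F(A)$.

For $|t|\le1$, $|\lambda_l|\le1$ and $\|A\|\le B$, each entry of the matrix is at most $C^N$ times a number depending only on $B$. Hence $|\Phi|\le\exp(CN^2)$ there, once $N$ is large in terms of $B$.

Write $\Phi=\sum_k\Phi_k(A)t^k$. Modulo $t^{k+1}$, the determinant in (\ref{eq:loop}) equals $\tau(\ell_1,\dots,\ell_N)$ for the functionals
\[
\ell_l=\partial_0+\lambda_l\sum_{s\le k}\bigl(\pi(\varphi_l(t))-y_l\bigr)^s\partial_s\quad\text{at }y_l.
\]
So $\Phi_k\in\Lambda$ by Proposition \ref{prop:tau}. In each entry, the coefficient of $t^s$ has degree at most $s$ in $A$. Therefore $\Phi_k\in\Lambda_k$.

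By Cauchy's inequality, $|\Phi_k|\le\exp(CN^2)$ for $\|A\|\le B$. Thus $F'=\sum_{k\le C_2N^2}\Phi_kt_0^k$ has the required property if $C_2$ is large in terms of $C$ and $t_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rank}}

(1) By assumption, $z=(z_1,\dots,z_g)$ takes the same value $z^0$ at all the $A^\iota$. For each monomial $H^\beta$ in (\ref{eq:gens}), choose $Q_\beta\in\Lambda$ with leading form $H^\beta$. By Lemma \ref{lem:cas} and Proposition \ref{prop:gr}, the products $(z-z^0)^\alpha Q_\beta$ of degree at most $k$ form a basis of $\Lambda_k$. Those with $|\alpha|\ge j$ are killed by $J_j$. At most $j^g(k+1)^D$ remain.

\medskip
(2) We construct many polynomials in the traces, together with dual linear forms of controlled size. We then apply Lemma \ref{lem:approx}.

The systems $A^\iota$ have regular singularities, so their monodromy representations are irreducible and pairwise non-isomorphic. For each $\iota$, choose a polynomial $f_\iota$ of degree at most $n-1$ in the $t_\gamma$ which equals $1$ at $A^\iota$ and $0$ at the other $n-1$ points. Choose also $w$ functions $u_{\iota1},\dots,u_{\iota w}$ of the form $t_\gamma-t_\gamma(A^\iota)$ which are part of a coordinate system on $GL_r^m$ at $\Mon(A^\iota)$. For multi-indices $\alpha\in\Z_{\ge0}^w$ with $|\alpha|<j/2b$, put
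\[
F_{\iota,\alpha}=f_\iota^{\,j}\,u_\iota^\alpha.
\]
The number of these functions is at least $nj^w/C$ and at most $nj^w$. Each is a combination of products of at most $N=nj$ traces, and the absolute values of its coefficients have sum $\exp(O(j))$.

Let $\theta_1,\dots,\theta_w$ be the pullbacks by $\Mon$ of the coordinate vector fields $\partial/\partial u_{\iota a}$. They are meromorphic near $A^\iota$, and $\cJ\theta_a$ is holomorphic by Cramer's rule. By induction, $\cJ^{2|\alpha|}\theta^\alpha$ is a differential operator of order $|\alpha|$ with holomorphic coefficients. (For this use of the Jacobian, cf.\ \cite{To}.)

By Lemma \ref{lem:jac}, there is a line through $A^\iota$ on which $\cJ$ vanishes at $A^\iota$ to order less than $b$. In this line fix a small closed disc centred at $A^\iota$, on which $f_\iota$ has no zero and $\cJ$ has no zero except possibly the centre. For a holomorphic function $F$ on $\cA$, let $\delta_{\iota,\alpha}(F)$ be the mean value of
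\begin{equation}\label{eq:dual}
\frac1{\alpha!}\,\theta^\alpha\bigl(f_\iota^{-j}F\bigr)
\end{equation}
over the boundary circle. These linear forms have three properties.

\begin{enumerate}
\item[(a)] \emph{$\delta_{\iota,\alpha}(F)=0$ if $F$ vanishes to order $\ge j$ at $A^\iota$.} Indeed, the restriction of (\ref{eq:dual}) to the disc then has order at least $j-|\alpha|-2|\alpha|(b-1)>0$ at the centre. In particular, $\delta_{\iota,\alpha}$ factors through $J_j$.
\item[(b)] \emph{The matrix $\bigl(\delta_{\iota,\alpha}(F_{\iota',\alpha'})\bigr)$ is the identity.} For $\iota'\ne\iota$ this follows from (a). For $\iota'=\iota$, the function (\ref{eq:dual}) is $\binom{\alpha'}{\alpha}u_\iota^{\alpha'-\alpha}$, or $0$ if $\alpha\not\le\alpha'$, and its mean value is its value at the centre.
\item[(c)] \emph{There is $B$, independent of $j$, such that}
\[
|\delta_{\iota,\alpha}(F)|\le\exp(O(j))\sup_{\|A\|\le B}|F(A)|.
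\]
Indeed, $\Mon$ is a local biholomorphism near the circle, so the $\theta_a$ are coordinate vector fields there. We apply Cauchy's inequality on polydiscs of a fixed radius.
\end{enumerate}

For large $j$, Lemma \ref{lem:approx} gives $F'_{\iota,\alpha}\in\Lambda_{C_2n^2j^2}$ which differ from $F_{\iota,\alpha}$ by at most $\exp(-j^2+O(j))$ on $\|A\|\le B$. By (b) and (c), the entries of $\bigl(\delta_{\iota,\alpha}(F'_{\iota',\alpha'})\bigr)$ differ from those of the identity by at most $\exp(-j^2+O(j))$. This matrix has size at most $nj^w$, so it is invertible for large $j$. By (a), the vectors $J_j(F'_{\iota,\alpha})$ are linearly independent. \qed

\section{Proof of Theorem \ref{thm:fixed}}\label{sec:proof}

Let $K$ be a number field containing the $a_i$ and the entries of all the $A^\iota$.

\subsection{The non-archimedean estimate}

For a finite place $v$ of $K$, put
\[
\kappa_v=\max_\nu\frac{\|q\|_v}{|q(x_\nu)|_v}\ge1,\qquad
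\beta_v=\max\bigl(1,\ \max_{\iota,i}|A_i^\iota|_v\bigr).
\]
Then $\sum_vd_v\log\kappa_v\le C$, and $\beta_v=1$ for almost all $v$.

\begin{Lemma}\label{lem:padic}
Let $\delta$ be the operation of taking one Taylor coefficient of order $<j$ at $A^\iota$. Let $|\bs|=k\le k_*$ with $k_*\ge1$. Then
\begin{equation}\label{eq:small}
|\delta P_\bs|_v\le\kappa_v^k\,(k_*\beta_v)^{Mr^2j}\,R_v(A^\iota)^{-k}.
\end{equation}
If $\beta_v=1$, then also
\begin{equation}\label{eq:large}
|\delta P_\bs|_v\le\kappa_v^k\,|k!|_v^{-1}.
\end{equation}
\end{Lemma}

\begin{proof}
Since $q^s\,\delta A_{[s]}$ is a polynomial in $x$ and $x_\nu\in\Z$, we have
\[
|\delta A_{[s]}(x_\nu)|_v\le\kappa_v^s\,\|\delta A_{[s]}\|_v.
\]
By Lemma \ref{lem:P}(1) and the Leibniz rule, it suffices to prove for all such $\delta$ and all $s\le k_*$ that
\[
\|\delta A_{[s]}\|_v\le(k_*\beta_v)^{rj}R_v(A^\iota)^{-s},\qquad\text{and}\qquad
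\|\delta A_{[s]}\|_v\le|s!|_v^{-1}\ \text{ if }\beta_v=1.
\]

The entries of $s!A_{[s]}$ are polynomials with integer coefficients in the entries of the $A_i$ and in the functions $(x-a_i)^{-1}$. These functions have Gauss norm at most $1$. This gives the second bound.

For the first, extend $v$ to $\Qb$, and let $Z\in\cA(\Qb)$ have $v$-integral entries. The system $A^\iota+\e Z$ over $\Qb[\e]/(\e^j)$ is a system of rank $rj$ over $\Qb(x)$. It is block triangular with diagonal blocks $A^\iota$, and its matrix has norm at most $\beta_v$. By Theorem \ref{thm:known}(1) and (3), for $u<j$ the coefficient of $\e^u$ in $(A^\iota+\e Z)_{[s]}$ has norm at most $(k_*\beta_v)^{rj}R_v(A^\iota)^{-s}$.

This coefficient is a polynomial in $Z$, and its coefficients are the matrices $\delta A_{[s]}$ with $\delta$ of order $u$. The residue field of $v$ on $\Qb$ is infinite. Hence the supremum of the norm over all integral $Z$ is the maximum of the norms of these coefficients.
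\end{proof}

\subsection{The choice of the degree}

Let $j$ be large. We look for a degree at which $\chi_j$ grows substantially. Let $u_0$ and $u_1$ be the least nonnegative integers with
\[
32^{u_0}\ge n^{1/2D},\qquad32^{u_1}\ge C_1n^2.
\]
Then $u_0\le u_1$. Proposition \ref{prop:rank} and the relation $w=g+2D$ give
\[
\chi_j(32^{u_0}j^2)\le64^Dn^{1/2}j^w,\qquad\chi_j(32^{u_1}j^2)\ge nj^w/C_1.
\]
Suppose that $\chi_j(32^uj^2)<2\chi_j(32^{u-1}j^2)$ for all $u_0<u\le u_1$. Then $n/C_1\le2^{u_1}64^Dn^{1/2}$. Since $2^{u_1}\le2(C_1n^2)^{1/5}$, we get $n\le C$, and the theorem holds.

We may therefore assume that for each large $j$ there is $k_*=32^uj^2$, with $u_0<u\le u_1$, such that
\begin{equation}\label{eq:double}
L:=\chi_j(k_*)\ge2\chi_j(k_*/32).
\end{equation}
Note that $j^2\le k_*=O(j^2)$ and $\log L=O(\log j)$.

By Lemma \ref{lem:P}(2), we can choose $P_1,\dots,P_L$ among the $P_\bs$, with degrees $k_1\le\dots\le k_L\le k_*$, so that the following holds:
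\begin{equation}\label{eq:basis}
\text{for each }k\le k_*,\text{ the }J_j(P_l)\text{ with }k_l\le k\text{ form a basis of }J_j(\Lambda_k).
\end{equation}
Let $\bar k$ be the mean of the $k_l$. By (\ref{eq:double}), at least half of the $k_l$ exceed $k_*/32$. Hence
\begin{equation}\label{eq:mean}
\bar k\ge k_*/64\ge\tfrac12n^{1/2D}j^2.
\end{equation}
Finally, choose Taylor coefficients $\delta_1,\dots,\delta_L$ of order $<j$ at the points $A^\iota$ such that
\[
\Delta=\det(\delta_iP_l)_{1\le i,l\le L}\in K^\times.
\]

\subsection{The product formula}

First let $v$ be archimedean, given by an embedding of $K$ in $\C$. We apply \S\ref{sec:det} to the images of the $a_i$. Only finitely many configurations occur in this way, so the constants $C$ can be chosen uniformly. By Lemma \ref{lem:P}(2), the condition (\ref{eq:basis}) is a statement of linear algebra over $K$ about the vectors $J_j(P_\bs)$. So it holds for every embedding.

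Consequently $\Delta$ is unchanged when each $P_l$ with $k_l\ge1$ is replaced by the polynomial $Q_l\in P_l+\Lambda_{k_l-1}$ of Proposition \ref{prop:arch}. For fixed $B$, the numbers $\max(1,B/\sqrt k)^k$ are bounded in $k$. Cauchy's inequality on unit polydiscs around the $A^\iota$ therefore gives
\[
\log|\delta_iQ_l|\le-\tfrac12k_l\log k_l+Ck_l+O(1).
\]
The same holds for the constant polynomial with $k_l=0$, reading $0\log0=0$. Expanding the determinant and using the convexity of $k\log k$, we obtain
\begin{equation}\label{eq:A}
\frac1L\log|\Delta|_v\le-\tfrac12\bar k\log\bar k+Ck_*+O(\log j).
\end{equation}

Next let $\Sigma$ be the set of finite places $v\mid p$ for which $p\le k_*/j$ or $\beta_v>1$. Since $k_*/j\ge\sqrt{k_*}$, Chebyshev's bound for the number of primes gives
\[
\sum_{v\in\Sigma}d_v\log(k_*\beta_v)\le Ck_*/j+O(\log j).
\]
For $v\in\Sigma$ we use (\ref{eq:small}), with $k$ replaced by $k_*$ on the right. This bound is constant along each row of $\Delta$. Each row belongs to one system $A^\iota$, and $\rho(A^\iota)\le T$. Hence
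\begin{equation}\label{eq:B}
\frac1L\sum_{v\in\Sigma}d_v\log|\Delta|_v\le(T+C)k_*+O(j\log j).
\end{equation}

For the remaining finite places we use (\ref{eq:large}), which is constant along each column. We have $|k!|_v^{-1}\le p^{k/(p-1)}$, and $|k!|_v=1$ for $p>k$. By Mertens' theorem,
\begin{equation}\label{eq:C}
\frac1L\sum_{v\nmid\infty,\ v\notin\Sigma}d_v\log|\Delta|_v
\le C\bar k+\bar k\sum_{k_*/j<p\le k_*}\frac{\log p}{p-1}
\le\bar k\log j+Ck_*.
\end{equation}

The product formula, together with (\ref{eq:A}), (\ref{eq:B}) and (\ref{eq:C}), gives
\[
\tfrac12\bar k\log(\bar k/j^2)\le(T+C)k_*+O(j\log j).
\]
For large $j$ the last term is at most $k_*$. Now (\ref{eq:mean}) yields
\[
\frac1{2D}\log n-\log2\le128\,(T+C).
\]
This proves Theorem \ref{thm:fixed}, and hence Theorem \ref{thm:main}. \qed

\section{Applications and examples}\label{sec:appl}

\subsection{Power series with integer coefficients}

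The \emph{size} of a vector $y=\sum y_sx^s\in K[[x]]^r$ is
\[
\sigma(y)=\limsup_{s\to\infty}\frac1s\sum_vd_v\log^+\max_{u\le s}|y_u|_v,
\]
where $v$ runs over all places. We quote the quantitative form of the Chudnovskys' theorem, combined with the theorem of Bombieri and Andr\'e.

\begin{Theorem}[{\cite[Ch.\ VII, \S2 and Ch.\ VIII]{DGS}}; see also \cite{Le}]\label{thm:chud}
Let $y\in K[[x]]^r$ solve $y'=Gy$ and have components which are linearly independent over $K(x)$. Let $q\ne0$ be a polynomial such that $qG$ is polynomial. Then $\rho(G)\le c_0(\sigma(y)+1)$, where $c_0$ depends only on $r$, $q$ and $\deg(qG)$.
\end{Theorem}

\begin{proof}[Proof of Corollary \ref{cor:integer}]
We may assume that $0\in S$ and that the minimal equation of the series $f$ has order $r$. Its companion system is a $G$-operator by Theorem \ref{thm:chud}. By Lemma \ref{lem:fuchs}, it is equivalent to some $A\in\cA(K)$. The system $A$ has a solution
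\[
y=W\cdot(f,f',\dots,f^{(r-1)})^t,\qquad W\in GL_r(K(x)),
\]
with linearly independent components. Multiplying $W$ by a power of $x$, we may assume $y\in K[[x]]^r$. The system remains in $\cA$, because $0\in S$.

Let $b_v$ be the minimum of $1$ and of the numbers $|a_i|_v$ with $a_i\ne0$. We claim that $y$ converges for $|x|_v<b_v$. For archimedean $v$ this holds because $A$ is Fuchsian. For finite $v$, the series $f$ converges on the open unit disc, so $y$ is meromorphic there with finitely many poles. A meromorphic solution of $y'=A(x)y$ has no pole at a point where $A(x)$ is regular. This proves the claim.

The coefficients of $y$ are $v$-integral for almost all $v$. So only finitely many places contribute to $\sigma(y)$, and
\[
\sigma(y)\le\sum_vd_v\log(1/b_v)\le C.
\]
By Theorem \ref{thm:chud}, $\rho(A)\le C$. The same bound holds for every irreducible factor by Theorem \ref{thm:known}(1). Now apply Theorem \ref{thm:main}.
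\end{proof}

\subsection{Curves and fields of moduli}

Let $X$ be a smooth connected curve over $\Qb$, and fix a nonconstant rational function $x$ on $X$. The generic fibre of a connection $V$ on $X$ is a differential module over $\Qb(x)$. We define $\rho(V)$ to be the global inverse radius of this module.

\begin{Corollary}\label{cor:curve}
There are constants $C$ and $c$, depending only on $X$, $x$ and $r$, such that $X$ carries at most $C\exp(cT)$ isomorphism classes of irreducible connections of rank $r$ with $\rho\le T$.
\end{Corollary}

\begin{proof}
As a module over $\Qb(x)$, the generic fibre of $V$ has rank $r\deg x$. It is nonsingular outside a finite set depending only on $X$ and $x$. Choose an irreducible submodule $V_0$. Then $\rho(V_0)\le T$, so Theorem \ref{thm:main} bounds the number of possible $V_0$. The generic fibre of $V$ is a quotient of $\Qb(X)\otimes_{\Qb(x)}V_0$, which has at most $r\deg x$ composition factors. Finally, a connection on $X$ is determined by its generic fibre.
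\end{proof}

\begin{Corollary}
Let $G$ be an irreducible $G$-operator of rank $r$, nonsingular outside $S\cup\{\infty\}$. With $C$ and $c$ as in Theorem \ref{thm:main}, its field of moduli over $\Q(S)$ has degree at most $C\exp(c\rho(G))$.
\end{Corollary}

\begin{proof}
All conjugates of $G$ over $\Q(S)$ have the same $\rho$ and are nonsingular outside $S\cup\{\infty\}$.
\end{proof}

\subsection{Accessory parameters}

For Fuchsian operators of any order with given singular points, Theorem \ref{thm:main} bounds the number of irreducible monodromy representations which occur with $\rho\le T$. In order two, which includes the equations of Heun and Lam\'e, it bounds the number of accessory parameters themselves.

\begin{Corollary}
Fix algebraic singular points $a_1,\dots,a_m,\infty$ with $m\ge2$, and fix two rational exponents at each of them. Consider the irreducible Fuchsian operators of order two over $\Qb(x)$ with these data and with no scalar local monodromy. At most $C\exp(cT)$ values of the accessory parameters give such an operator with $\rho\le T$.
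\end{Corollary}

\begin{proof}
It suffices to show that the monodromy determines the operator. This is classical, and we recall the argument. Two such operators have the same Wronskian $W$ up to a constant. Suppose that they have bases of solutions $(u_1,u_2)$ and $(\tilde u_1,\tilde u_2)$ with the same monodromy. Then $h=(u_1\tilde u_2-u_2\tilde u_1)/W$ is rational.

At each singular point, change both bases by the same matrix so that the local monodromy is in Jordan form. Since it is not scalar, comparison of exponents gives
\[
h=O\bigl((x-a_i)\log(x-a_i)\bigr)\ \text{ at }a_i,\qquad h=O(x\log x)\ \text{ at }\infty.
\]
So $h$ is a polynomial of degree at most $1$ with $m\ge2$ zeros, and $h=0$. The two bases are therefore proportional. The factor is constant, by comparison of Wronskians.
\end{proof}

\begin{Example}\label{ex:sharp}
(1) The $N$ equations $y'=ay/(Nx)$, $0\le a<N$, are pairwise inequivalent. They have $R_p=1$ for $p\nmid N$ and $R_p\ge|N|_p\,p^{-1/(p-1)}$ for $p\mid N$. Hence $\rho\le2\log N$. So the count in Theorem \ref{thm:main} can grow exponentially with $T$.

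(2) Let $E\to\mathbf P^1$ be an elliptic double cover over $\Qb$. The direct images of the rank one connections on $E$ of finite order greater than $2$ are irreducible $G$-operators of rank two. They all have the same four singular points, with exponents $0$ and $1/2$ modulo $\Z$, and they form infinitely many equivalence classes. So a bound on $\rho$ is needed even when the local monodromy is fixed.
\end{Example}

\begin{thebibliography}{DGS}

\bibitem[An1]{An1} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Math. E13, Vieweg, 1989.

\bibitem[An2]{An2} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, in: Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem[AB]{AB} D.~V.~Anosov and A.~A.~Bolibruch, \emph{The Riemann--Hilbert problem}, Aspects of Math. E22, Vieweg, 1994.

\bibitem[Be]{Be} A.~Beauville, \emph{Jacobiennes des courbes spectrales et syst\`emes hamiltoniens compl\`etement int\'egrables}, Acta Math. 164 (1990).

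\bibitem[Beu]{Beu} F.~Beukers, \emph{On Dwork's accessory parameter problem}, Math. Z. 241 (2002).

\bibitem[Bom]{Bom} E.~Bombieri, \emph{On $G$-functions}, in: Recent progress in analytic number theory, Vol.~2, Academic Press, 1981.

\bibitem[Bo]{Bo} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

\bibitem[BC]{BC} J.-B.~Bost and F.~Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.

\bibitem[CDT]{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem[CC]{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Lecture Notes in Math. 1135, Springer, 1985, 52--100.

\bibitem[De]{De} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

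\bibitem[Dw1]{Dw1} B.~Dwork, \emph{Arithmetic theory of differential equations}, Symposia Math. XXIV, Academic Press, 1981.

\bibitem[Dw2]{Dw2} B.~Dwork, \emph{Differential operators with nilpotent $p$-curvature}, Amer. J. Math. 112 (1990).

\bibitem[DGS]{DGS} B.~Dwork, G.~Gerotto and F.~J.~Sullivan, \emph{An introduction to $G$-functions}, Ann. of Math. Studies 133, Princeton Univ. Press, 1994.

\bibitem[DR]{DR} B.~Dwork and P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980), 559--577.

\bibitem[EG]{EG} P.~Etingof and V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).

\bibitem[GM]{GM} P.~Gavrylenko and A.~Marshakov, \emph{Free fermions, $W$-algebras and isomonodromic deformations}, Theoret. and Math. Phys. 187 (2016).

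\bibitem[Ka1]{Ka1} N.~M.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem[Ka2]{Ka2} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton Univ. Press, 1996.

\bibitem[La]{La} M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque 198--200 (1991).

\bibitem[Le]{Le} G.~Lepetit, \emph{Quantitative problems on the size of $G$-operators}, arXiv:2109.08737.

\bibitem[Li]{Li} D.~Litt, \emph{Irrationality and differential equations: the work of Calegari, Dimitrov, and Tang}, arXiv:2611.31507.

\bibitem[LM]{LM} A.~Lubotzky and A.~R.~Magid, \emph{Varieties of representations of finitely generated groups}, Mem. Amer. Math. Soc. 58 (1985), no.~336.

\bibitem[Pr]{Pr} C.~Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

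\bibitem[SW]{SW} G.~Segal and G.~Wilson, \emph{Loop groups and equations of KdV type}, Publ. Math. IH\'ES 61 (1985).

\bibitem[To]{To} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\bibitem[Wi]{Wi} G.~Wilson, \emph{Collisions of Calogero--Moser particles and an adelic Grassmannian}, Invent. Math. 133 (1998).

\bibitem[Za]{Za} D.~Zagier, \emph{Integral solutions of Ap\'ery-like recurrence equations}, in: Groups and symmetries, CRM Proc. Lecture Notes 47, Amer. Math. Soc., 2009.

\end{thebibliography}

\end{document}
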